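\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rk}{\operatorname{rank}}

\title{Hilbert-Kunz multiplicities and tight closure\\ in graded dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a standard graded domain over $\Z/p$. When $A$ has dimension 2, Brenner and Trivedi showed that its Hilbert-Kunz multiplicity $\mu(A)$ is rational, and Brenner showed that the tight closure of a homogeneous ideal of finite colength is its plus closure. Monsky predicted algebraic irrational and transcendental multiplicities from a conjecture about a nodal cubic. Truong has proved that conjecture, and obtains a transcendental multiplicity in dimension 7. We show here that the graded two-dimensional theory already breaks down in dimension 3, for every $p$. If $r_1,r_2,\ldots$ is any sequence of non-negative integers computable in linear space, and $Q$ is a large power of $p$, there is an $A$ of dimension 3 with $\mu(A)=a+b\sum r_eQ^{-3e}$, where $a$ and $b\neq0$ are rational. So $\mu(A)$ can be transcendental, or algebraic of any prescribed degree. The same construction shows that in dimension 3 tight closure membership is undecidable, and that tight closure differs from plus closure.
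\end{abstract}

\section{A family of syzygy spaces}

In this section we study the syzygies between three powers of linear forms, along one line in the space of exponents. Syzygies of unexpectedly low degree occur at every scale, at positions indexed by words. In Section 2 we use these words as the memory of a machine, and in Section 3 we place the whole arrangement in a graded ring. The main results are Theorems \ref{main}, \ref{examples} and \ref{tight}.

Throughout, $k=\Z/p$, and $Q\ge 16p^2$ is a power of $p$. We write $u_+$ for $\max(u,0)$. Set $\beta_0=0$, $\beta_1=1$ and $\beta_m=Q^{m-1}+\beta_{m-2}$. Then $\beta_m<2Q^{m-1}$ and $\beta_m=Q^{m+1}/(Q^2-1)+O(1)$. Set
\[
\alpha_m=\beta_m+\beta_{m-1}=(Q^m-1)/(Q-1).
\]

\begin{definition}
For integers $m\ge1$, $t$ and $\sigma$, $K_m(t,\sigma)$ is the space of column vectors $(L,S)$ with entries in $k[y,y^{-1}]$ such that:
\begin{enumerate}
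\item[(1)] The exponents appearing in $L$ lie in $[t+\sigma,\ t+\beta_m-\sigma]$.
\item[(2)] The exponents appearing in $S$ lie in $[\sigma,\ \beta_{m-1}-\sigma]$.
\item[(3)] $(y-1)^{\alpha_m}$ divides $L+S$.
\end{enumerate}
\end{definition}

Suppose $m\ge2$ and $\sigma\ge0$. Since $\beta_m<\alpha_m$, a non-zero element of this space has $S\ne0$. Then $2\sigma\le\beta_{m-1}$, and so
\begin{equation}\label{small}
K_m(t,\sigma)\neq0\quad\Longrightarrow\quad \sigma<Q^{m-2}.
\end{equation}

\begin{lemma}\label{step}
Suppose $m\ge2$, $\sigma\ge0$, $d\ge1$, and $t=dQ^{m-1}-t'$ with $0\le t'\le Q^{m-1}-\beta_{m-1}$. Set $Y=y^{Q^{m-1}}$ and
\[
W_d(Y)=\begin{pmatrix}0&-d(Y-1)Y^d\\ 1&Y^d\end{pmatrix}.
\]
\begin{enumerate}
\item[(1)] If $p\nmid d$, $W_d(Y)$ maps $K_m(t,\sigma)$ bijectively onto $(Y-1)y^tK_{m-1}(t',\sigma)$.
\item[(2)] If $p\mid d$, $(L,S)\mapsto S$ maps $K_m(t,\sigma)$ bijectively onto the polynomials with exponents in $[\sigma,\beta_{m-1}-\sigma]$.
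\end{enumerate}
\end{lemma}

\begin{proof}
The hypothesis on $t'$ puts the exponents of $Y^dS$ in the interval allowed for $L$. Now $(y-1)^{\alpha_m}=(Y-1)(y-1)^{\alpha_{m-1}}$. The pairs satisfying (1) and (2) of the definition, with $Y-1$ dividing $L+S$, are just those with
\[
L=(Y-1)L'-Y^dS,
\]
where $L'$ has exponents in $[t+\sigma,t+\beta_{m-2}-\sigma]$. For such a pair, $(L+S)/(Y-1)=L'-(1+Y+\cdots+Y^{d-1})S$, and this is congruent to $L'-dY^dS$ modulo $Y-1$. As $\alpha_{m-1}\le Q^{m-1}$, condition (3) says that $(y-1)^{\alpha_{m-1}}$ divides $L'-dY^dS$.

When $p\nmid d$, these conditions say exactly that $(-dY^dS,L')$ is in $y^tK_{m-1}(t',\sigma)$. Multiplying by $Y-1$ we get (1). When $p\mid d$, they force $L'=0$, since $\beta_{m-2}<\alpha_{m-1}$, and leave $S$ free.
\end{proof}

\begin{lemma}\label{window}
Suppose $2\le r\le n$, and that $d_1,\ldots,d_r$ are integers in $[2,Q-3]$, with $d_1,\ldots,d_{r-2}$ prime to $p$. Given $t$, set $t_0=t$ and $t_i=d_iQ^{n-i}-t_{i-1}$. Suppose that $|t_r|\le\sigma$.
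\begin{enumerate}
\item[(1)] If $1\le i<r$ and $\sigma<Q^{n-i-1}$, then $0\le t_i\le Q^{n-i}-\beta_{n-i}$. In particular $d_i=\lceil t_{i-1}/Q^{n-i}\rceil$.
\item[(2)] If $K_n(t,\sigma)\ne0$, then $\sigma<Q^{n-r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $t_i=(d_{i+1}Q^{n-i-1}-d_{i+2}Q^{n-i-2}+\cdots)\pm t_r$. The alternating sum lies between $Q^{n-i-1}$ and $(Q-3)Q^{n-i-1}$, and $\beta_{n-i}<2Q^{n-i-1}$. This gives (1).

For (2), suppose that $i<r$ and $K_{n-i+1}(t_{i-1},\sigma)\neq0$. By \eqref{small}, $\sigma<Q^{n-i-1}$. If $i=r-1$ we're done. If not, (1) and Lemma \ref{step} show that $K_{n-i}(t_i,\sigma)\ne0$, and we continue.
\end{proof}

We also need the total size of these spaces. The syzygies between $u^{a_1}$, $v^{a_2}$ and $(u-v)^{a_3}$ form a free $k[u,v]$-module on two homogeneous generators, whose degrees add up to $a_1+a_2+a_3$. The absolute value of the difference of the degrees is the syzygy gap $\delta(a_1,a_2,a_3)$. Suppose $t\ge0$. Dividing by $y^\sigma$ and homogenizing, we identify $K_n(t,\sigma)$ with the syzygies of degree $t+\beta_n-2\sigma$ for the exponents $(t,\ t+\beta_n-\beta_{n-1},\ \alpha_n)$. So if $\delta_t$ is the gap for these exponents,
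\begin{equation}\label{gap}
\dim K_n(t,\sigma)=(\tfrac12\delta_t-2\sigma+1)_++(-\tfrac12\delta_t-2\sigma+1)_+ .
\end{equation}

Han \cite{Han} evaluated $\delta$; see also \cite{Mason}. It extends to a continuous function on $[0,\infty)^3$ with $\delta(pv)=p\,\delta(v)$. Let $h(v)$ be $(1-\rho)_+$, where $\rho$ is the $\ell^1$-distance from $v$ to the set of points of $\Z^3$ with odd coordinate sum. Suppose the coordinates of $v$ satisfy the triangle inequalities. Han's theorem says that $\delta(v)=p^{-i}h(p^iv)$, where $i$ is the least integer with $h(p^iv)>0$, and that $\delta(v)=0$ if there is no such $i$.

\begin{lemma}\label{integral}
Let $v(\xi)=\left(\xi,\ \xi+\frac1{Q+1},\ \frac1{Q-1}\right)$. If $\xi_1$ and $\xi_2$ are rational numbers in $[\frac2Q,\frac12]$, then $\int_{\xi_1}^{\xi_2}\delta(v(\xi))^2\,d\xi$ is rational.
\end{lemma}

\begin{proof}
For real $\xi$ let $f(\xi)=p^{-i}h(p^iv(\xi))$, where $i$ is the least integer $\ge0$ making this positive. Let $f(\xi)=0$ if there is none. On $[\frac2Q,\frac12]$ the coordinates of $v(\xi)$ satisfy the triangle inequalities and have sum $\le2$. So $h(p^iv(\xi))=0$ for $i<0$, and $f(\xi)=\delta(v(\xi))$ there.

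Both $v(\xi+1)-v(\xi)=(1,1,0)$ and $Q^2v(\xi)-v(Q^2\xi)=(0,Q-1,Q+1)$ have even coordinate sum. It follows that $f$ has period 1, and that $[0,1]$ is cut by finitely many rational points into intervals of two kinds. On those of the first kind $p^i<Q^2$, and $f$ is linear with rational coefficients. On those of the second kind $f(\xi)=Q^{-2}f(Q^2\xi)$.

Take a common denominator $l$ for the cut points, $\xi_1$ and $\xi_2$. Let $F_j$, for $j$ in $\Z/l$, be the integral of $f^2$ over $[j/l,(j+1)/l]$. Each $F_j$ is either rational, or is $Q^{-6}$ times a sum of $Q^2$ of the $F$'s. This rational linear system is a contraction, and its unique solution is rational.
\end{proof}

\section{Matrices computed by automata}

We next construct a pair of algebraic functions whose Frobenius powers act on the spaces of Section 1 through a prescribed sequence of matrices. Two of the ideas are old. The relation between finite automata and algebraic functions in characteristic $p$ goes back to Christol \cite{Chr}. And Grabowski \cite{Gra} encoded Turing machines in the kernels of operators in order to produce $\ell^2$-Betti numbers.

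\begin{definition}
Let $\Sigma$ be a finite alphabet. For each $e\ge0$ let $M_e$ be a matrix over $k$, with rows and columns indexed by the words of length $e$. The sequence $M_e$ is ``automatic'' if there are square matrices $\Gamma(d,d')$, a row $\lambda$ and a column $\iota$, all over $k$, with
\[
M_e(d_1'\cdots d_e',\ d_1\cdots d_e)=\lambda\,\Gamma(d_e,d_e')\cdots\Gamma(d_1,d_1')\,\iota .
\]
\end{definition}

A regular set of words in $\Sigma\times\Sigma$ gives an automatic sequence of $0$-$1$ matrices. A difference of automatic sequences is automatic.

\begin{definition}
A sequence $r_1,r_2,\ldots$ of non-negative integers is ``computable in linear space'' if a deterministic Turing machine, given $e$, writes down $r_e$ in binary using $O(e)$ cells in all. We set $r_0=0$.
\end{definition}

\begin{lemma}\label{machine}
For such a sequence there are an alphabet $\Sigma$, a letter $d_*$ and an automatic sequence $M_e$ with the following properties. Call a word ``admissible'' if it begins with $d_*$.
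\begin{enumerate}
\item[(1)] $M_e(\omega',\omega)=0$ unless $\omega$ is admissible.
\item[(2)] On the span of the admissible words, the kernel of $M_{e+1}$ has dimension $r_e$. So $\rk M_{e+1}=|\Sigma|^e-r_e$.
\item[(3)] There is a regular set $\mathcal I$ of admissible words such that, whenever $r_e\ne0$, the coefficients of some vector in this kernel have sum 1 over $\mathcal I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an input alphabet with at least $r_e$ words of each length $e\ge1$. There is a deterministic one-tape machine that keeps its input on a read-only track, never leaves the $e$ input cells, always halts, and accepts just the first $r_e$ words of length $e$. Add a further track holding a clock with $e$ digits, in a base so large that no run from an initial configuration fills it. A configuration together with a clock reading is coded by a word of length $e$ in some alphabet $\Sigma$.

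Define a partial map $f$ on $\Sigma^e$ as follows. On a non-halting configuration whose clock isn't full, $f$ performs one step and advances the clock. It sends an accepting configuration to the initial configuration for the same input, with clock 0. Elsewhere $f$ is undefined. The graph of $f$ is a regular set of words in $\Sigma\times\Sigma$. Because of the clock, each cycle of $f$ contains an initial configuration with clock 0. It contains only one, since the input never changes. So $f$ has just $r_e$ cycles.

Extend $f$ linearly to $k^{\Sigma^e}$, taking it to be 0 where it was undefined. The sums over the cycles form a basis of the kernel of $1-f$. Fix any letter $d_*$, and let $M_{e+1}(d_*\omega',d_*\omega)$ be the $(\omega',\omega)$ entry of $1-f$, taking $f=0$ when $e=0$. Let all other entries, and $M_0$, be 0. For $\mathcal I$ take the words $d_*\omega$ with $\omega$ an initial configuration with clock 0.
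\end{proof}

Fix such a sequence $M_e$. Take $Q$ so large that we can identify $\Sigma$ with a set of integers $d$, prime to $p$, with $p<d<Q/p$. From now on $n$ is a large multiple of 6, $q=Q^n$, and $P=k[x^{\pm1},y^{\pm1}]$. Set $x_i=x$ for odd $i$ and $x_i=(xy)^{-1}$ for even $i$, so that $x_iy=x_{i+1}^{-1}$. An exponent in square brackets is to be applied to each entry of a matrix.

\begin{definition}\label{defz}
For $i$ in $\Z/2$ set
\[
G_i=\sum_{d,d'\in\Sigma}\Gamma(d,d')\otimes y^{2d'}x_{i+1}^{d}W_d(y),\qquad
h_i=\lambda\otimes(0,1)\,x_i^{-p(Q-1)/Q}.
\]
$z_1$ and $z_2$ are row vectors over an algebraic closure of $k(x,y)$ with
\[
z_i^{[Q]}=h_i+z_{i+1}G_i ,
\]
and $z=(z_L,z_S)$ is the row $z_1(\iota\otimes 1_2)$.
\end{definition}

These equations express the $Q$th power of each unknown as a polynomial of degree $\le1$ in the unknowns. So they define a non-zero finite algebra, and have a solution. Iterating them gives
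\begin{equation}\label{iterate}
z^{[q]}=g+z_1^{[Q^2]}\Theta,\qquad
\Theta=G_{n-2}^{[Q^2]}\cdots G_1^{[Q^{n-1}]}(\iota\otimes1_2),
\end{equation}
where $g=\sum_{e=0}^{n-3}h_{e+1}^{[Q^{n-e-1}]}G_e^{[Q^{n-e}]}\cdots G_1^{[Q^{n-1}]}(\iota\otimes1_2)$. The entries of $g$ and $\Theta$ lie in $P$, and the exponents appearing in them are $O(q)$.

For a word $\omega=d_1\cdots d_e$ set $[\omega]=\sum d_iQ^{n-i}$. Let $W_\omega$ be the product of the matrices $x_{i+1}^{d_iQ^{n-i}}W_{d_i}(y^{Q^{n-i}})$, with the factor $i=1$ on the right. Then
\begin{equation}\label{g}
g=\sum_{e=1}^{n-3}\ \sum_{\omega,\omega'\in\Sigma^e}M_e(\omega',\omega)\,y^{2[\omega']}\,x_{e+1}^{-p(Q-1)Q^{n-e-2}}\,(0,1)\,W_\omega .
\end{equation}
The rows of $\Theta$ are $k[y]$-linear combinations of rows of the $W_\omega$ with $\omega$ of length $n-2$.

\begin{theorem}\label{rank}
Let $J$ be a finite set of integers containing all $t$ with
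\begin{equation}\label{core}
(p-\tfrac14)Q^{n-2}\le d_*Q^{n-1}-t\le(Q/p-1)Q^{n-2}.
\end{equation}
For $\sigma\ge1$ let $K=\bigoplus_{t\in J}x^tK_n(t,\sigma)$. Let $\pi_\sigma:P\to P$ discard the monomials whose $x$-exponent has absolute value $\ge\sigma$. Then:
\begin{enumerate}
\item[(1)] The rank of $\kappa\mapsto\pi_\sigma(g\kappa)$ on $K$ is
\[
(2\sigma-1)\sum_{e=1}^{n-3}(\rk M_e)(\beta_{n-e-1}-2\sigma+1)_+ .
\]
\item[(2)] If $\sigma\ge Q^2$, $\pi_\sigma$ kills each entry of $\Theta\kappa$ for all $\kappa$ in $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\omega=d_1\cdots d_e$ be admissible, with $e\le n-3$. Set $d_{e+1}=d_{e+2}=p$, and define the $t_i$ as in Lemma \ref{window}, with $r=e+2$. When a term of \eqref{g} belonging to $\omega$ is applied to $x^tK_n(t,\sigma)$, every monomial that results has $x$-exponent $\pm t_{e+2}$. So $\pi_\sigma$ kills the result unless $\epsilon=t_{e+2}$ satisfies $|\epsilon|<\sigma$. Write $t(\omega,\epsilon)$ for the $t$ that gives this $\epsilon$.

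If $K_n(t,\sigma)\ne0$ for this $t$, then $\sigma<Q^{n-e-2}$ by Lemma \ref{window}(2). Whenever $\sigma<Q^{n-e-2}$, Lemma \ref{window}(1) lets us apply Lemma \ref{step}(1) $e$ times. We find that $W_\omega$ maps $x^tK_n(t,\sigma)$ bijectively onto $\Pi_e\,x_{e+1}^{t_e}K_{n-e}(t_e,\sigma)$, where
\[
\Pi_e=\prod_{i=1}^e(y^{Q^{n-i}}-1).
\]
Since $d_{e+1}=p$, Lemma \ref{step}(2) then identifies $K_n(t,\sigma)$ with the polynomials $S$ having exponents in $[\sigma,\beta_{n-e-1}-\sigma]$.

Call $(\omega,\epsilon)$ ``active'' if $|\epsilon|<\sigma$ and $2\sigma\le\beta_{n-e-1}$. We have shown that only active pairs contribute. For an active pair, $t(\omega,\epsilon)$ determines $d_1,\ldots,d_{e+1}$ by Lemma \ref{window}(1). As $p$ isn't in $\Sigma$, distinct active pairs give distinct $t$. These $t$ all satisfy \eqref{core}. For when $e\ge2$, $t_1$ lies between $(d_2-1)Q^{n-2}$ and $d_2Q^{n-2}$, while when $e=1$, $t_1=p(Q-1)Q^{n-3}+\epsilon$.

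So each $\kappa$ in $K$ has a coordinate $S_{\omega,\epsilon}$ for each active pair, and these coordinates can be prescribed independently. As $t_e-p(Q-1)Q^{n-e-2}=\epsilon$,
\begin{equation}\label{read}
\pi_\sigma(g\kappa)=\sum_{e,\,\epsilon,\,\omega'}y^{2[\omega']}\,\Pi_e\,x_{e+1}^{\epsilon}\sum_{\omega}M_e(\omega',\omega)S_{\omega,\epsilon}.
\end{equation}
The $y$-exponents in $x_{e+1}^\epsilon S_{\omega,\epsilon}$ lie in $[0,\beta_{n-e-1}]$, and $\beta_{n-e-1}<Q^{n-e-1}$. Write a $y$-exponent of the term $(e,\epsilon,\omega')$ with $n$ digits in base $Q$. For $i\le e$ its $i$th digit is $2d'_i$ or $2d_i'+1$, and the next digit is 0. So it determines $e$ and $\omega'$, and the $x$-exponent then determines $\epsilon$. Thus different terms of \eqref{read} have no monomial in common, and (1) follows.

For (2), apply Lemma \ref{window}(2) to a word $\omega$ of length $r=n-2$. The monomials in $W_\omega x^tK_n(t,\sigma)$ have $x$-exponent $\pm t_r$. If this space is non-zero and $|t_r|<\sigma$, then $\sigma<Q^2$.
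\end{proof}

\section{Two ideals, compared}

Let $H$ be the hexagon $|\xi|,|\eta|,|\eta-\xi|\le1$. Let $P_j$ be the span of the monomials of $P$ with exponent in $jH$, and let $B=\bigoplus_{j\ge0}P_js^j$. Then $B$ is a normal standard graded toric ring of dimension 3. In a finite extension of $B$ we'll construct two ideals, $I$ and $I_0$. The multiplicity of $I_0$ is rational, and the two multiplicities differ by a rational multiple of $\sum(\rk M_e)Q^{-3e}$.

Set $N=Q^6-1$, $\theta=1/(Q^3-1)$, $\bar q=q-1$ and $j_0=\theta\bar q$. Note that $N$ divides $\bar q$. Let $\Omega$ be a finite extension of $k(x,y)$ containing $x^{1/N}$, $y^{1/N}$, a $(Q-1)$st root $w$ of $y-1$, and the entries of the $h_i$ and $z_i$. Let $\nu$ be its degree.

\begin{definition}
$R_j$ is the set of $f$ in $\Omega$ with $fs^j$ integral over $B$, and $R=\bigoplus_{j\ge0}R_js^j$.
\end{definition}

$R$ is a domain, finite over $B$, and $R_j\subset R_{j+1}$. Fractional monomials and $w$ each lie in some $R_j$. So do the entries of the $z_i$: after these are multiplied by a large power of $s$, the equations of Definition \ref{defz} show that they generate a finite $B$-algebra.

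In what follows $b,b',\ldots$ denote integers that are independent of $n$ and $j$. Since $R$ is a finite graded $B$-module of rank $\nu$, we can choose $b$, a basis $e_1,\ldots,e_\nu$ of $\Omega$ over $k(x,y)$ lying in $wR_b$, and $c\ne0$ in $P$, so that
\begin{equation}\label{basis}
cR_j\subset\bigoplus_i e_iP_{j+b}\ \text{ for all } j,\qquad R_j=P_{j-b}R_b\ \text{ for } j\ge b .
\end{equation}
Note one consequence. If $m_1,m_2,\ldots$ are monomials of $P$, and no two of the $m_iP_{j+b}$ have a monomial in common, then the sum of the $m_iR_j$ is direct.

\begin{definition}
Let $V_j\subset P$ and $V_j'\subset\Omega$ be subspaces depending on $n$ and $j$. We say $V$ ``governs'' $V'$ if there are $b'$ and $c'\neq0$, independent of $n$ and $j$, with $\bigoplus e_iV_{j-b'}\subset V_j'$ and $c'V_j'\subset\bigoplus e_iV_{j+b'}$.
\end{definition}

Suppose this holds for $j$ in an interval of length $O(q)$, and all the dimensions are $O(q^2)$. Then $\nu\dim V_{j-b'}\le\dim V_j'\le\nu\dim V_{j+b'}$. Summing over the interval gives
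\begin{equation}\label{govern}
\sum_j\dim V_j'=\nu\sum_j\dim V_j+O(q^2).
\end{equation}

Let $\cF$ be a finite set whose elements are monomials with exponent in $\frac1N\Z^2$, or $w$ times such monomials. For $f$ in $\cF$, $f^{q-1}$ is in $P$. Set
\[
\cF_j=\sum_{f\in\cF}f^{q-1}P_j,\qquad \cF'_j=\sum_{f\in\cF}f^qR_j .
\]
Each $f$ and each $e_i/f$ lies in some $R_{b'}$. So by \eqref{basis}, $\cF_j$ governs $\cF_j'$.

Suppose $\cF$ consists of all the monomials with exponent in $\Delta\cap\frac1N\Z^2$. Here $\Delta$ is a polygon bounded by lines on which one of $\xi$, $\eta$, $\eta-\xi$ takes a constant value in $\frac1N\Z$. Then for $j\ge\bar q/N$, $\cF_j$ is spanned by the monomials with exponent in $\bar q\Delta+jH$. For $\Delta$ is a union of small triangles of the lattice. And if $\tau$ is such a triangle, $\tau+\frac1NH$ is the union of the translates of $\frac1NH$ by the vertices of $\tau$.

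Choose $\xi_1$ and $\xi_2$ in $\frac1N\Z$, within $Q^{-5}$ of $\frac{d_*}Q-\frac{Q/p-1/2}{Q^2}$ and $\frac{d_*}Q-\frac{p-1/2}{Q^2}$ respectively. They lie in $[\frac2Q,\frac12]$.

\begin{definition}
$\cL$, $\cS$, $w^{-1}\cC$ and $\cD$ are the sets of monomials $x^\xi y^\eta$, with $\xi$ and $\eta$ in $\frac1N\Z$, satisfying:
\[
\begin{array}{lll}
\cL: & \xi_1-2\theta\le\xi\le\xi_2+2\theta,\quad & \theta\le\eta-\xi\le\frac Q{Q^2-1}-\theta\\[3pt]
\cS: & \xi_1-2\theta\le\xi\le\xi_2+2\theta, & \theta\le\eta\le\frac 1{Q^2-1}-\theta\\[3pt]
w^{-1}\cC:\quad & \xi_1\le\xi\le\xi_2, & |\eta|\le1\\[3pt]
\cD: & \theta\le|\xi|\le C_1, & |\eta|\le C_1
\end{array}
\]
$K_j$ is the space of $(L,S)$ in $\cL_j\times\cS_j$ with $L+S$ in $\cC_j$. $K'_j$ is defined in the same way from the primed spaces.
\end{definition}

The integer $C_1$ is chosen as follows. Take $C_0$ with $z_L\cL$ and $z_S\cS$ contained in $R_{C_0}$. Then take $C_1\ge C_0+2$ so large that for $j\le3j_0$ all exponents in $gK_j$ and $\Theta K_j$ lie in the square $[-C_1\bar q,C_1\bar q]^2$.

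We always write $\sigma=j_0-j$. No monomial of $\cD_j$ has $x$-exponent of absolute value $<\sigma$. When $j\ge\bar q/N$, $\cD_j$ contains all the other monomials of the square. So for such $j$, and on the square, reduction modulo $\cD_j$ is the map $\pi_\sigma$ if $j<j_0$, and is zero if $j\ge j_0$.

\begin{lemma}\label{identify}
Suppose $0\le j\le2j_0$, and let $J_j$ be the set of integers in $[\bar q\xi_1-j,\ \bar q\xi_2+j]$. Then:
\begin{enumerate}
\item[(1)] $J_j$ contains all $t$ satisfying \eqref{core}. For $t$ in $J_j$, $\frac12\delta_t\le\beta_{n-2}+1$. If in addition $t$ isn't in $J_0$, then $\frac12\delta_t=\beta_{n-2}$.
\item[(2)] $K_j=\bigoplus_{t\in J_j}x^tK_n(t,\sigma)$, and this is 0 when $j\le\bar q/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $t_1=d_*Q^{n-1}-t$, and note that $2j_0<3Q^{n-3}$. The values of $t_1$ at the ends of $J_j$ are within $\frac18Q^{n-2}$ of $(Q/p-\frac12)Q^{n-2}$ and $(p-\frac12)Q^{n-2}$. This gives the first assertion. It also shows that Lemma \ref{step}(1) applies throughout $J_j$. So for $\sigma'\ge0$, $K_n(t,\sigma')$ is isomorphic to $K_{n-1}(t_1,\sigma')$, which is 0 when $2\sigma'>\beta_{n-2}$. If $t$ isn't in $J_0$, Lemma \ref{step}(2) applies to this last space, with $d=p$ or $Q/p$, and gives its dimension. Comparing with \eqref{gap} we get (1).

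Suppose $j\ge\bar q/N$. All the spaces are graded by the exponent $t$ of $x$. For $t$ in $J_j$, the pieces of $\cL_j$ and $\cS_j$ are given by the two intervals in the definition of $K_n(t,\sigma)$. Since $w^{q-1}=(y-1)^{\alpha_n}$, the piece of $\cC_j$ consists of multiples of $(y-1)^{\alpha_n}$. It contains every such multiple with $y$-exponents in $[-\bar q,\bar q]$, and this range contains both intervals. For other $t$ the piece of $\cC_j$ is 0. These $t$ contribute nothing, since the $y$-exponents in $\cL_j$ exceed $Q^{n-1}$ while those in $\cS_j$ don't.

This proves (2) for $j\ge\bar q/N$. When $j\le\bar q/N$, $2\sigma\ge2Q^{n-3}>\beta_{n-2}$ and the right hand side is 0. So is $K_j$, which is contained in $K_{\bar q/N}$.
\end{proof}

\begin{lemma}\label{tail}
There is a $b'$ such that $z^{[q]}\kappa-g\kappa$ lies in $R_{b'}\cD_{j+Q^2}$ whenever $j\le3j_0$ and $\kappa$ is in $K_j$.
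\end{lemma}

\begin{proof}
By \eqref{iterate} it's enough to show that the entries of $\Theta\kappa$ lie in $\cD_{j+Q^2}$. When $\sigma\ge Q^2$ this follows from Lemma \ref{identify} and Theorem \ref{rank}(2). Otherwise $j+Q^2>j_0$, and $\cD_{j+Q^2}$ contains all the monomials of the square.
\end{proof}

\begin{lemma}\label{Y}
For $j\le2j_0$, $Y_j=gK_j+\cD_j$ governs $Y_j'=z^{[q]}K_j'+\cD_j'$.
\end{lemma}

\begin{proof}
For each $b'$ there is a $b''$ with $R_{b'}\cD_j\subset\cD'_{j+b''}$. So if $\kappa$ is in $K_j$, Lemma \ref{tail} shows that $e_ig\kappa$ and $z^{[q]}e_i\kappa$ differ by an element of $\cD'_{j+O(1)}$. As $e_i\kappa$ is in $K'_{j+O(1)}$, we get the first inclusion.

Now take $\kappa$ in $K'_j$. Since the $e_i$ are linearly independent over $P$, $c\kappa=\sum e_i\kappa_i$ with each $\kappa_i$ in $K_{j+O(1)}$. Then $cz^{[q]}\kappa-\sum e_ig\kappa_i$ is in $\cD'_{j+O(1)}$. Multiplying by $c$ once more gives
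\begin{equation}\label{csquared}
c^2z^{[q]}\kappa-\sum e_i\,g(c\kappa_i)\ \in\ \bigoplus e_i\cD_{j+O(1)} .
\end{equation}
Each $c\kappa_i$ is in $K_{j+O(1)}$, and the second inclusion follows.
\end{proof}

Take $C_2\ge C_0$ with $\cL$, $\cS$, $\cC$ and $\cD$ contained in $R_{C_2}$. Set $l=2C_2+3$ and $D=2l$. Let $\cV$ consist of the six monomials at the vertices of $DH$.

\begin{definition}\label{ideals}
$I$ is the ideal of $R$ generated by the $fs^D$, where $f$ runs over
\[
(1+x^lz_L)\cL,\qquad(1+x^lz_S)\cS,\qquad\cC,\qquad x^l\cD,\qquad\cV .
\]
$I_0$ is defined in the same way with $z_L$ and $z_S$ replaced by 0.
\end{definition}

Because of $\cV$, both ideals have finite colength. All dimensions below are taken over $k$.

\begin{theorem}\label{difference}
\[
\dim R/I_0^{[q]}-\dim R/I^{[q]}=\frac{\nu q^3}{12(Q^2-1)^3}\sum_{e\ge1}(\rk M_e)Q^{-3e}+O(q^2).
\]
\end{theorem}

\begin{proof}
We compare the ideals in degree $qD+j$, omitting the power of $s$. There $I^{[q]}$ consists of the elements
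\[
(L+S+C)+x^{lq}(z_L^qL+z_S^qS+E)+V,
\]
with $L$, $S$, $C$, $E$, $V$ in $\cL_j'$, $\cS_j'$, $\cC_j'$, $\cD_j'$, $\cV_j'$. We get $I_0^{[q]}$ by dropping $z_L^qL+z_S^qS$.

When $j=2j_0$, the dropped term lies in $R_{(C_0+1)q}=P_{(C_0+1)q-b}R_b$. This is contained in $\cD_{j_0}R_b$, and so in $\cD'_{2j_0}$. Multiplying repeatedly by $P_1$ we see that the dropped term lies in $\cD'_j$ for all $j\ge2j_0$. So the two ideals agree in those degrees.

Suppose $j\le2j_0$, and let $R'=R_{(C_2+1)q}$. The three summands displayed above lie in $R'$, $x^{lq}R'$ and $\sum_{m\in\cV}m^qR'$. By the remark following \eqref{basis} these spaces are independent. Projecting to the first of them, we find that the pieces of $I^{[q]}$ and $I_0^{[q]}$ have the same image. The kernels are $x^{lq}Y_j'\oplus\cV'_j$ and $x^{lq}\cD_j'\oplus\cV_j'$.

So the left hand side is $\sum_{j\le2j_0}\dim Y_j'/\cD_j'$. By Lemma \ref{Y} and \eqref{govern} this is $\nu\sum_{j\le 2j_0}\dim Y_j/\cD_j+O(q^2)$. The terms with $j\ge j_0$ vanish, and Lemma \ref{identify} and Theorem \ref{rank}(1) evaluate the others. To finish, note that $\sum_{\sigma\ge1}(2\sigma-1)(\beta-2\sigma+1)_+=\beta^3/12+O(\beta^2)$, that $\beta_{n-e-1}=Q^{n-e}/(Q^2-1)+O(1)$, and that $\rk M_e\le Q^e$.
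\end{proof}

\begin{theorem}\label{rational}
The limit of $q^{-3}\dim R/I_0^{[q]}$ is rational.
\end{theorem}

\begin{proof}
Call a function of $q$ ``good'' if its quotient by $q^3$ has a rational limit. Choose an integer $C$ so that $I_0^{[q]}$ contains everything of degree $>qD+C\bar q$. The sum of the $\dim R_i$ up to this degree is good. Set $U_j=\cL_j+\cS_j+\cC_j$ and $E_j=U_j+x^{l\bar q}\cD_j+\cV_j$. Then $E_j$ governs the piece of $I_0^{[q]}$ of degree $qD+j$. By \eqref{govern} we must show that $\sum_{j\le C\bar q}\dim E_j$ is good.

If $\cF$ is a set of monomials, the sum of the $\dim\cF_j$ between two fixed rational multiples of $\bar q$ is good. For it counts the lattice points in $\bar q$ times a fixed finite union of rational polytopes. The same holds for $\cC$, since $\dim\cC_j=\dim(w^{-1}\cC)_j$.

Consider first the $j\le2j_0$. Here $\dim E_j$ is the sum of the dimensions of $\cL_j$, $\cS_j$, $\cC_j$, $\cD_j$ and $\cV_j$, less $\dim K_j$. We compute $\sum\dim K_j$ from Lemma \ref{identify} and \eqref{gap}. For $t$ outside $J_0$, $\frac12\delta_t=\beta_{n-2}$. So these $t$ give Riemann sums for a rational piecewise linear function on two rational triangles, and their contribution is good. Each $t$ in $J_0$ contributes $2j_0^2+\frac18\delta_t^2+O(q)$. Since $\beta_n-\beta_{n-1}=\bar q/(Q+1)$ and $\alpha_n=\bar q/(Q-1)$, the continuity of $\delta$ gives
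\[
q^{-3}\sum_{t\in J_0}\delta_t^2\ \longrightarrow\ \int_{\xi_1}^{\xi_2}\delta(v(\xi))^2\,d\xi .
\]
This is rational by Lemma \ref{integral}.

Now take $j=2j_0$ and $t$ in $J_j$. Then $\sigma=-j_0$, and by \eqref{gap}, $\dim K_n(t,\sigma)=4j_0+2$. The two intervals defining this space have $\alpha_n+4j_0+2$ integer points between them. So the monomials they allow span $k[y,y^{-1}]/(y-1)^{\alpha_n}$. It follows that $U_j$ doesn't change if $\cC$ is replaced by the set of monomials with $\xi_1\le\xi\le\xi_2$ and $-1\le\eta\le1+\frac1{Q-1}$. Multiplying by $P_1$ we get the same for all $j\ge2j_0$. So for these $j$, $E_j$ is $\cF_j$ for a fixed set $\cF$ of monomials, and the rest of the sum is good.
\end{proof}

\section{Transcendence results}

Let $A$ be a standard graded $k$-algebra, with irrelevant ideal $\mathfrak m$. Then $\mu(A)$ is the limit of $q^{-\dim A}\dim_k A/\mathfrak m^{[q]}$ as $q$ runs over the powers of $p$; see \cite{M83}. When $A$ is a domain of dimension 2 it is rational, by theorems of Brenner \cite{B1} and Trivedi \cite{Tri}.

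\begin{theorem}\label{main}
Let $p$ be any prime, and let $r_1,r_2,\ldots$ be computable in linear space. Then for every sufficiently large power $Q$ of $p$ there is a standard graded domain $A$ of dimension 3 over $\Z/p$ with
\[
\mu(A)=a+b\sum_{e\ge1}r_eQ^{-3e},\qquad a\text{ and }b\text{ rational},\ b>0 .
\]
\end{theorem}

\begin{proof}
Let $A$ be the $k$-subalgebra of $R$ generated by the listed generators of $I$. They all have degree $D$, so on dividing degrees by $D$ we get a standard graded domain. As $\mathfrak mR=I$ has finite colength, $R$ is a finite $A$-module, of rank $\nu'$ say. So $A$ has dimension 3, and $q^{-3}\dim R/I^{[q]}\to\nu'\mu(A)$. By Lemma \ref{machine}(2), $\sum(\rk M_e)Q^{-3e}$ is a rational number minus $Q^{-3}\sum r_eQ^{-3e}$. Now use Theorems \ref{difference} and \ref{rational}.
\end{proof}

Every step of the construction is effective. Given a machine for the $r_e$ and a linear bound for its space, one can compute a suitable $Q$ and presentations of $R$ and $A$.

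\begin{theorem}\label{examples}
For each prime $p$, consider the standard graded domains $A$ of dimension 3 over $\Z/p$.
\begin{enumerate}
\item[(1)] There is one with $\mu(A)$ transcendental, and in fact a Liouville number.
\item[(2)] For each $d\ge1$ there is one with $\mu(A)$ algebraic of degree $d$.
\item[(3)] No algorithm decides from a presentation of $A$ whether $\mu(A)$ is rational.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) let $r_e$ be 1 when $e$ is a factorial, and 0 otherwise.

For (2) take a prime $\ell$ not dividing $pd$, and a positive multiple $m$ of $d^2$ with $m\equiv1+\ell$ mod $\ell^2$. Let $r_e$ be the coefficient of $X^e$ in $(1-mX)^{-1/d}$. It is a positive integer $\le m^e$, and the recursion $d(e+1)r_{e+1}=m(de+1)r_e$, with $r_1=m/d$, computes it in linear space. Take $Q\equiv1$ mod $\ell^2$. Then $1+\sum r_eQ^{-3e}$ is a $d$th root of $Q^3/(Q^3-m)$. As $\ell$ exactly divides $Q^3-m$, this number has degree $d$.

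For (3), given a Turing machine, let $r_e$ be 1 when $e$ is a factorial and the machine hasn't halted after $e$ steps, and 0 otherwise. Then $\mu(A)$ is rational just when the machine halts.
\end{proof}

\begin{remarks}
Monsky showed in \cite{Alg} that a conjecture about $h=x^3+y^3+xyz$ in characteristic 2 makes $\mu(f+h)$ algebraic for a large class of $f$, and in \cite{Trans} that it leads to transcendental multiplicities. Truong \cite{Tru} has proved the conjecture. This gives a quadratic irrational in dimension 4, and Truong also finds a transcendental value for a hypersurface of dimension 7 over $\Z/2$. The first unconditional irrational values are due to Brenner \cite{B3}, who begins with finite length modules over three-dimensional quartic cones and a quadratic irrationality. Das, Landsittel and Pham obtained transcendental values for ideals over uncountable algebraically closed fields; see the introduction to \cite{Tru}.

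What Theorem \ref{examples} adds is that transcendence occurs over the prime field in the first dimension allowed by \cite{B1} and \cite{Tri}. On the other hand our rings have very large embedding dimension, and we don't claim that they are normal. The method says nothing about three-dimensional hypersurfaces.
\end{remarks}

\section{Tight closure}

Let $A$ be a domain. An element $u$ of an $A$-module $\cM$ is in the tight closure of 0 if there is a $c'\ne0$ such that $c'u^q=0$ in the Frobenius pull-back $F^*_q\cM$, for all large powers $q$ of $p$ \cite{HH}. It's enough to have this for our $q=Q^n$, since applying Frobenius fills in the powers between. The tight closure $\mathfrak a^*$ of an ideal is defined by taking $\cM=A/\mathfrak a$. It contains the plus closure $\mathfrak a^+$, which consists of the elements that fall into $\mathfrak aA'$ for some finite extension domain $A'$.

Brenner \cite{B2} showed that $\mathfrak a^*=\mathfrak a^+$ for homogeneous ideals of finite colength in two-dimensional graded domains over a finite field. Brenner and Monsky \cite{BM} showed that this fails over a field containing a transcendental element. We now show that it fails over $\Z/p$ in dimension 3. The plan is to dualize the calculation of Section 3.

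Write the characteristic function of the set $\mathcal I$ of Lemma \ref{machine}(3) as $d_1\cdots d_e\mapsto\lambda^\sharp\Gamma^\sharp(d_e)\cdots\Gamma^\sharp(d_1)\iota^\sharp$. Define $z^\sharp$ and $g^\sharp$ just as we defined $z$ and $g$, but from
\[
G_i^\sharp=\sum_{d}\Gamma^\sharp(d)\otimes x_{i+1}^dW_d(y),\qquad
h_i^\sharp=\lambda^\sharp\otimes(0,1)\,x_i^{-p(Q-1)/Q}y^{-1/Q^2}.
\]
Take $\Omega$, $C_0$, $C_1$ and $C_2$ large enough to serve for both $z$ and $z^\sharp$. Lemma \ref{tail} holds for $z^\sharp$, with the same proof. The argument that gave \eqref{read} gives
\begin{equation}\label{readsharp}
\pi_\sigma(g^\sharp\kappa)=\sum_{e,\,\epsilon}y^{-Q^{n-e-3}}\,\Pi_e\,x_{e+1}^\epsilon\sum_{\omega\in\mathcal I\cap\Sigma^e}S_{\omega,\epsilon}.
\end{equation}

The definition of $R_j$ makes sense for $j$ in $\frac1N\Z$. Let $\bar R=\bigoplus R_js^j$ be the resulting finite extension of $R$, and let $\cH$ be its top local cohomology module. Then $\cH=\bar R\otimes_B\cH_B$, where $\cH_B$ is the top local cohomology of $B$. Now $\cH_B$ is the quotient of $P[s^{\pm1}]$ having as a basis the classes $[ms^{-i}]$, where $i>0$ and $m$ is a monomial with exponent in the interior of $iH$ \cite[\S6.3]{BH}. Frobenius acts on it by taking $p$th powers. Set $\zeta=s^{1-\theta}\otimes[s^{-C_2-1}]$, so that $\zeta^q=s^{1-\theta}\otimes[s^{-C_2q-j_0-1}]$. The $x$-exponents in $\cD_j$ have absolute value $\ge j_0-j$, and so for integers $j$ and $j'$
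\begin{equation}\label{kill}
\cD_j\,s^{C_2q+j'}\zeta^q=0\quad\text{when } j'>j .
\end{equation}

\begin{definition}
Form a matrix with three rows, and with one column for each element $f$ of $\cL$, $\cS$, $\cC$ and $\cD$. In the four cases this column is $s^{C_2}f$ times
\[
(1,z_L,z_L^\sharp),\qquad(1,z_S,z_S^\sharp),\qquad(1,0,0),\qquad(0,1,0).
\]
$\Phi$ consists of the first two rows, and $\psi$ is the third. $\cM$ is the quotient of the free $\bar R$-module of row vectors by the rows of $\Phi$. Finally $u$ is the element $\psi\otimes\zeta$ of $\cM\otimes\cH$.
\end{definition}

\begin{lemma}\label{criterion}
$u$ is in the tight closure of 0 in $\cM\otimes\cH$ if and only if every $r_e$ is 0.
\end{lemma}

\begin{proof}
The pull-back of $\cM\otimes\cH$ is $F_q^*\cM\otimes\cH$. A map $F_q^*\cM\to\bar R$ is a column $v$ with $\Phi^{[q]}v=0$, and it sends $u^q$ to the element $v(u^q)=(\psi^{[q]}v)\zeta^q$ of $\cH$. If $v$ has entries in $R_js^j$, with $j$ an integer, it gives a $\kappa$ in $K_j'$ with $z^{[q]}\kappa$ in $\cD_j'$. Every such $\kappa$ arises in this way, and
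\[
v(u^q)=(z^{\sharp[q]}\kappa)\,s^{C_2q+j}\zeta^q .
\]

Suppose every $r_e$ is 0. We claim that a fixed non-zero element of $\bar R$ kills all the $v(u^q)$. We may take $v$ homogeneous, and at the cost of a factor $s$ may assume that its degree $j$ is an integer. If $j>j_0$, a fixed power of $s$ will do, since $\cH$ vanishes in large degrees.

If $j\le j_0$, \eqref{csquared} shows that $c^2\kappa=\sum e_i\kappa_i$, where $\kappa_i$ is in $K_{j'}$, $g\kappa_i$ is in $\cD_{j'}$, and $j'=j+O(1)$. Then $g^\sharp\kappa_i$ is in $\cD_{j'}$ as well. This is automatic when $j'\ge j_0$. When $j'<j_0$, each $M_e$ is injective on the span of the admissible words. So \eqref{read} forces all the coordinates $S_{\omega,\epsilon}$ of $\kappa_i$ to vanish, and we apply \eqref{readsharp}. By Lemma \ref{tail} for $z^\sharp$, $c^2z^{\sharp[q]}\kappa$ lies in $R_{b'}\cD_{j+b'}$. Now \eqref{kill} shows that $c^2$ times a fixed power of $s$ kills $v(u^q)$, proving the claim.

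The graded dual of $F_q^*\cM\otimes\cH$ is $\operatorname{Hom}(F_q^*\cM,\cH^\vee)$. The module $\cH^\vee$ is finitely generated and torsion-free of rank one, so a fixed non-zero element of $\bar R$ multiplies it into a copy of $\bar R$. By the claim, a fixed non-zero multiple of $u^q$ pairs to zero with the whole dual, and so is 0.

Suppose on the other hand that $r_{e-1}\ne0$. Take a vector $(\gamma_\omega)$ in the kernel of $M_e$ as in Lemma \ref{machine}(3). Let $\sigma=Q^{n-e-3}$ and $j=j_0-\sigma$. Choose $\kappa$ in $K_j$ with $S_{\omega,0}=\gamma_\omega y^\sigma$ for $\omega$ of length $e$, and with all other coordinates 0. By \eqref{read} and \eqref{readsharp}, $g\kappa$ and $g^\sharp\kappa-\Pi_e$ lie in $\cD_j$.

By Lemma \ref{tail}, $e_1\kappa$ comes from a column $v$ of degree $j+b'$, for any large fixed $b'$. Apart from its constant term $\pm1$, $\Pi_e$ only involves exponents $\ge Q^{n-e}>\sigma$. So Lemma \ref{tail} for $z^\sharp$ and \eqref{kill} give
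\[
v(u^q)=c_1\otimes[s^{-\sigma+b''}],
\]
where $c_1\neq0$ in $\bar R$ doesn't depend on $n$. Suppose that $c'u^q=0$ for all large $q$, with $c'\ne0$. Apply a $B$-linear map $\bar R\to B$ that doesn't vanish on $c'c_1$. We get a fixed non-zero element of $B$ that kills $[s^{-i}]$ for arbitrarily large $i$. The description of $\cH_B$ shows this to be impossible.
\end{proof}

\begin{theorem}\label{tight}
Fix a prime $p$. Consider triples $(A,\mathfrak a,f)$, where $A$ is a standard graded domain of dimension 3 over $\Z/p$, $\mathfrak a$ is a homogeneous ideal of finite colength, and $f$ is homogeneous.
\begin{enumerate}
\item[(1)] The set of triples with $f$ in $\mathfrak a^*$ is not recursively enumerable. In particular membership in $\mathfrak a^*$ is undecidable.
\item[(2)] There is a triple with $f$ in $\mathfrak a^*$ but not in $\mathfrak a^+$.
\end{enumerate}
\end{theorem}

\begin{proof}
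Given a Turing machine, let $r_e$ be 1 if it halts within $e$ steps, and 0 otherwise. By Lemma \ref{criterion} it runs forever just when $u$ is in the tight closure of 0. We'll compute a sequence of triples such that this happens just when $f$ is in $\mathfrak a^*$ for some triple of the sequence. As the machines that run forever can't be enumerated, (1) will follow.

Take a homogeneous system of parameters $f_1,f_2,f_3$. Then $\cM\otimes\cH$ is the direct limit of the $\cM_i=\cM/(f_1^i,f_2^i,f_3^i)\cM$. From some $i$ on we can compute compatible homogeneous $u_i$ in $\cM_i$ that map to $u$. Lyubeznik and Smith \cite{LS} showed that in a graded Artinian module over a positively graded algebra of finite type over a perfect field, an element of the tight closure of 0 is already in the tight closure of 0 in some finitely generated submodule. The inclusion of this submodule factors through some $\cM_i$, and on increasing $i$ we may assume that $u$ goes to $u_i$. So $u$ is in the tight closure of 0 just when some $u_i$ is.

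Write $\cM_i=\bar R^r/\mathcal N$, and lift $u_i$ to an element $\tilde u$ of $\bar R^r$ whose entries have degree $d$. Choose $r$ powers of $x$ in some $P_{D'}$, with exponents more than $2d+1$ apart. Multiplied by $s^{D'}$ they define a map $\phi:\bar R^r\to\bar R$. Let $\mathfrak a$ be generated by $\phi(\mathcal N)$ and all elements of degree $>D'+d$, and let $f=\phi(\tilde u)$.

If $u_i$ is in the tight closure of 0, then $f$ is in $\mathfrak a^*$. Conversely suppose that $c'f^q$ is in $\mathfrak a^{[q]}$ for all large $q$. We may take $c'$ homogeneous. For large $q$ the generators of degree $>D'+d$ play no part. And by the remark following \eqref{basis}, $\phi^{[q]}$ is injective in degree $qd+\deg c'$. So $c'u_i^q=0$.

Finally, $f$ and $\mathfrak a$ lie in the subring $k+\bar R_+$. Adjoining suitable roots of homogeneous generators of this subring gives a standard graded domain $A$ over $k$, finite over it. Membership in the tight closure of an ideal is unaffected by a finite extension of domains. So $(A,\mathfrak aA,f)$ is the triple we want, and (1) is proved.

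The triples with $f$ in $\mathfrak a^+$ can be enumerated, by running through the finite extension domains of $A$. Since $\mathfrak a^+\subset\mathfrak a^*$, (2) follows from (1).
\end{proof}

\end{document}
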